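\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\operatorname{E}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ind}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\df}{\mathfrak d}
\newcommand{\sh}{\mathfrak s}
\newcommand{\am}{\mathfrak a}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Not}[Thm]{Notation}
\numberwithin{equation}{section}

\title{The Optimal Berry--Esseen Constant for Convex Sets\\ at Small Lyapunov Ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

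\begin{document}
\maketitle

\begin{abstract}
We consider the normal approximation of a standardized sum $S$ of independent random
vectors in $\R^d$, uniformly over convex sets $A$. In terms of the Lyapunov ratio $L$ we prove
\[
\sup_A|P(S\in A)-\gamma(A)|\le\sqrt{2/\pi}\,\bigl(L-\tfrac16L^3\bigr)+o(L^3),
\]
where the remainder is uniform in the dimension, the number of summands and their laws.
Hence the multivariate Berry--Esseen inequality holds with the constant
$\sqrt{2/\pi}=0.7978\ldots$, and without remainder, as soon as $L$ is below an absolute
threshold. Neither coefficient can be improved in any dimension. The best dimension-free
constant known so far is $49.7$, and the result is also new for intervals on the line.
The proof uses a randomized continuity correction to isolate the nearly least favorable
sums, and treats these by conditioning on their exceptional summands.

\medskip\noindent
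\textbf{Keywords:} Berry--Esseen inequality, convex sets, optimal constant, higher order
asymptotics, Edgeworth expansion, continuity correction, volume sampling

\noindent\textbf{MSC:} 60F05, 60E15, 62E17
\end{abstract}

\section{Motivation/introduction}

The Berry--Esseen theorem bounds the error of the normal approximation by a multiple of the
Lyapunov ratio. For convex sets in $\R^d$, this multiple has recently been shown not to depend
on $d$. We ask which multiple is actually needed, and which sums and sets force it.

\subsection{Setup: independent vectors and convex sets}

An \emph{array} is a finite family $X_1,\dots,X_n$ of independent centered random vectors in
$\R^d$ with finite third moments. It is \emph{standardized} if $\sum_j\Cov X_j=I$. Let $\mu$ be
the law of $S=\sum_jX_j$, let $\gamma=\mathcal N(0,I)$, and let $\cC$ be the class of convex
Borel sets. We put
\[
\Delta=\sup_{A\in\cC}|\mu(A)-\gamma(A)|,\qquad L=\sum_j\E|X_j|^3,\qquad\kappa=\sqrt{2/\pi}.
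\]
By inner regularity, the supremum may be restricted to compact convex sets.

\paragraph{Bounds in $\R^d$}
Bentkus \cite{Be03,Be05} proved $\Delta\le Cd^{1/4}L$, and Rai\v c \cite{Ra19} obtained the
factor $42d^{1/4}+16$. Ling \cite[Thm.~1.1]{Li26} removed the dimension: every standardized
array satisfies
\begin{equation}\label{K}
\Delta\le KL
\end{equation}
with $K=980$. Zhilova \cite{Zh26} lowered this to $K=49.7$.

\paragraph{Sharp constants on the line}
For half-lines, Esseen \cite{Es56} found the constant $0.4097\ldots$, which is best possible for
a fixed law as $n\to\infty$. Chistyakov \cite{Ch02} solved a problem of Kolmogorov by showing that
it is valid for all arrays up to an error $o(L)$. He and Cheng \cite{HC26} removed this error
for identically distributed summands and large $n$. For intervals, which are the convex subsets of
$\R$, Dinev and Mattner \cite{DM13} showed that the counterpart of Esseen's constant is $\kappa$.

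\paragraph{Open issues}
The results on the line do not identify the best constant in \eqref{K} for any $d\ge2$, even as
$L\to0$. Several lattice directions and many faces of $A$ may then contribute at the same time.
Moreover, a limit relation gives no inequality, because it does not exclude that the limiting
constant is exceeded at every positive $L$. This second issue is open already for $d=1$.

\subsection{Organization of this paper and description of the results}

We settle both issues for small $L$. Theorem~\ref{main} provides an absolute $L_0>0$ such that
\begin{equation}\label{exact}
\Delta\le\sqrt{2/\pi}\;L\qquad\text{whenever }L\le L_0,
\end{equation}
and in no dimension can the constant be lowered. It also gives the sharp next term, which is of
order $L^3$. We do not compute $L_0$, and we do not decide whether \eqref{exact} holds for all $L$.

Section~\ref{corrsec} introduces the continuity correction and the first-order bound that it
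yields. Section~\ref{mainsec} states the theorem and checks it on explicit examples.
Section~\ref{relsec} compares our approach with earlier ones, and Section~\ref{ramsec} draws two
further conclusions. All proofs are in Appendix~\ref{proofsec}, where the proof of the theorem
begins with an outline. Appendix~\ref{auxsec} contains auxiliary results.

\begin{Not}
The constants $c,C>0$, and those implied by $\lesssim$ and $O(\cdot)$, are absolute. The symbol
$o(\cdot)$ refers to $L\to0$ and is uniform in everything else. We write $\varphi,\Phi$ for the
univariate normal density and distribution function, so that $\kappa=2\varphi(0)$, and $\varphi_d$
for the density of $\gamma$. For a signed measure $\pi$, $\|\pi\|$ is the total variation norm and
$\|\pi\|_\cC=\sup_{A\in\cC}|\pi(A)|$. For matrices, $\|\cdot\|$ is the operator norm. Finally,
$A\ominus B=\{x:x+B\subset A\}$.
\end{Not}

\section{A randomized continuity correction}\label{corrsec}

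If $S$ lives on a lattice, the classical remedy is to add a vector which is uniform on a
fundamental cell. In general there is no such cell: the summands may be only close to a lattice,
only in some directions, and on several scales. We let the summands supply a substitute.

\paragraph{The correction}
Let $(X_j')$ be an independent copy of the array and put
\[
D_j=X_j'-X_j,\qquad\nu=\tfrac12\sum_j\mathcal L(D_j).
\]
For a standardized array, $\int vv^{\top}d\nu=I$, and $\int|v|^3d\nu$ is at most four times the
Lyapunov ratio. Let $\mu_t$ be the law of $W_t=e^{-t}S+\sqrt{1-e^{-2t}}\,G$, where $G$ is an
independent centered normal vector with the covariance of $S$. Throughout,
\[
\ve=L^{1/160},\qquad t_0=(\ve^{16}L)^2,\qquad\sh(v)=\|\mu_{t_0}*\delta_v-\mu_{t_0}\|.
\]

\begin{Lem}\label{corr}
Let $L$ be small, and consider a standardized array with Lyapunov ratio at most $8L$. There is a
random finite family of vectors $v_k$ with $\sum_k|v_k|\le\ve$ and the following properties.
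Given the $v_k$, let $U$ be the law of $\sum_ku_kv_k$, with independent $u_k$ uniform on
$[-\frac12,\frac12]$. Then
\begin{itemize}
\item[(a)] $\E\sum_kf(v_k)\le(1-\ve)^{-1}\int_{|v|\le\ve}|v|^2f\,d\nu$ for all Borel $f\ge0$;
\item[(b)] $\E\sum_k\sh(v_k)\lesssim\ve$;
\item[(c)] $\E\|\mu_{t_0}*U-\gamma\|\lesssim\ve$.
\end{itemize}
\end{Lem}

By (b) the $v_k$ are approximate periods, and by (c) averaging over their cell removes the lattice
effect. Property (a) determines the price of this averaging.

\paragraph{A first-order bound}
For a compact convex set $A$ with nonempty interior and outer normal $\mathbf n$, let
\[
N(v)=\int_{\partial A}|\ip{\mathbf n}{v}|\,\varphi_d\,d\mathcal H^{d-1},\qquad
\Psi(x)=\tfrac12|x|^2N(x)\ind\{|x|\le2\ve\}+|q(x)|.
\]
Here $q$ is the remainder in the second-order Taylor expansion of $x\mapsto\gamma(A-x)$ at $0$.
For $A=\emptyset$ all three functions are $0$. Lemma~\ref{sections} shows that
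\begin{equation}\label{NPsi}
N(x)\le\kappa|x|,\qquad\Psi(x)\le(\tfrac\kappa2+C\ve)|x|^3.
\end{equation}

\begin{Prop}\label{first}
For every standardized array with small $L$ there is a symmetric convex body $B$ such that
\begin{equation}\label{shell}
\gamma\bigl((A+B)\setminus(A\ominus B)\bigr)\lesssim\ve L\qquad\text{for all convex }A,
\end{equation}
and the following holds. For each compact convex $A$ there is a set $A'$, either empty or a convex
body, with $A\ominus B\subset A'\subset A+B$, whose functions $N,\Psi$ satisfy
\begin{equation}\label{firsteq}
|\mu(A)-\gamma(A)|\le\sum_j\E\Psi(X_j)+\tfrac12\sum_j\E|X_j|^2\,\E N(X_j)+C\ve L.
\end{equation}
\end{Prop}

\section{Main Theorem}\label{mainsec}

\paragraph{Illustration}
Let $n$ be odd, and let $S$ be the sum of $n$ independent fair signs divided by $\sqrt n$. Then
$L=n^{-1/2}$, and $S$ avoids the interval $(-L,L)$. Hence
\begin{equation}\label{gap}
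\Delta\ge2\Phi(L)-1=\kappa\bigl(L-\tfrac16L^3\bigr)+O(L^5).
\end{equation}
For $d\ge2$, place this sum on the first axis and fill the other coordinates with many small normal
summands. This increases $L$ by as little as we like, and the slab $\{|x_1|<n^{-1/2}\}$ gives the
same error.

\begin{Thm}[Main Theorem]\label{main}
\begin{itemize}
\item[(a)] Uniformly over all dimensions and all standardized arrays,
\begin{equation}\label{maineq}
\Delta\le\sqrt{2/\pi}\,\bigl(L-\tfrac16L^3\bigr)+o(L^3)\qquad(L\to0).
\end{equation}
In particular, \eqref{exact} holds with an absolute $L_0>0$.
\item[(b)] In each dimension, equality in \eqref{maineq} holds along a sequence of arrays with
$L\to0$. Thus $\sup\{\Delta/L:L\le L_0\}=\sqrt{2/\pi}$ for every $d$.
\end{itemize}
\end{Thm}

\begin{Rem}
(a) No moments beyond the third are assumed, although the expansion is taken to order $L^3$.
There is no Cram\'er or lattice condition either.

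(b) If the total covariance $\Sigma$ is nonsingular, the theorem applies with
$L=\sum_j\E|\Sigma^{-1/2}X_j|^3$, because $\cC$ is affinely invariant.

(c) Let $\xi_j$ be i.i.d., centered, with covariance $I$ and $\beta=\E|\xi_1|^3$. Their normalized
sum satisfies $\Delta\le\kappa\beta/\sqrt n$ for all $n\ge(\beta/L_0)^2$.
\end{Rem}

\subsection{Cross-checks}

\paragraph{Check with the result of Dinev and Mattner}
For $d=1$ and a fixed law, the last remark gives $\limsup_n\sqrt n\,\Delta\le\kappa\beta$, which is
the upper bound in \cite{DM13}.

\paragraph{Check with the symmetric binomial law}
For even $n$, the central atom has mass $\kappa(L-\frac14L^3)+O(L^5)$. It has the same leading term
as \eqref{gap}, but a smaller next term. Atom and gap reappear as the cases $k=0$ and $k=-1$ of
\eqref{kcases} below, with exactly these coefficients. For $n=9$, the gap has normal measure $0.2611$,
while $\kappa(L-L^3/6)=0.2610$ and $\kappa L=0.2660$.

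\section{Relations to other approaches}\label{relsec}

Sharp constants on the line are usually obtained from characteristic functions and smoothing
inequalities such as that of Prawitz \cite{Pr72}. We follow this route at the very end, in the
language of Beurling's majorant \cite{Va85}. Showing first that a nearly extremal sum is almost
Bernoulli, and then arguing locally, is also the plan in \cite{HC26}. There it rests on variational
conditions for a single law on $\R$. Here the main work is the passage from $\R^d$ to one
coordinate, with errors that are negligible at order $L^3$ and do not depend on $d$.

We use \eqref{K} as an input, and we share several devices with its proofs. Smoothing by distance
functions is taken from \cite{Be03}. The splitting of the array, the use of different smoothing
widths on orthogonal subspaces (Lemma~\ref{shells}) and resampling with bounded displacement are in
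\cite{Li26}. Conditional applications of a convex-set bound after a cutoff occur in \cite{Zh26}.
Lemma~\ref{score} is a variant, under third moments, of the score estimates of Bonis \cite{Bo20};
see also \cite{FS26}. These devices lose constant factors, so we apply them only to error terms.

The leading term comes from Lemma~\ref{corr}. Its cell is drawn by volume sampling, a tool from
least squares regression \cite{DWH19}; we are not aware of an earlier use as a continuity
correction. The exceptional summands are singled out by iterated outlier removal in the manner
of Dunagan and Vempala \cite{DV04}.

\section{Ramifications}\label{ramsec}

\subsection{Summands of variable length}

Put $L'=\sum_j\E|X_j|\,\E|X_j|^2$, so that $L'\le L$. Inserting \eqref{NPsi} into \eqref{firsteq}
gives the following bound, which is trivial if $L$ is not small.

\begin{Prop}
Every standardized array satisfies $\Delta\le(L+L')/\sqrt{2\pi}+CL^{161/160}$.
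\end{Prop}

For a standardized binomial sum with any fixed success probability, $L+L'$ is the lattice span.
The mode therefore attains the leading term, whatever the value of $L'/L\in(0,1]$. For sums of
rare summands, where $L'/L\to0$, the constant drops to $\kappa/2$.

\subsection{Least favorable arrays}

For a unit vector $e$ let
\begin{equation}\label{lam}
\lambda(e)=\sum_j\E\bigl[|X_j|\,|X_j-\ip{X_j}{e}e|^2\bigr].
\end{equation}
This is the part of $L$ that is not spent on the direction $e$.

\begin{Prop}\label{least}
Along any sequence of arrays with $L\to0$ and equality in \eqref{maineq},
$\min_e\lambda(e)=o(L^3)$.
\end{Prop}

\appendix
\section{Proofs}\label{proofsec}

We assume throughout that $L$ is small. The following standard facts are used repeatedly.
\begin{itemize}
\item[(F1)] $\|\pi*\pi'\|_\cC\le\|\pi\|\,\|\pi'\|_\cC$.
\item[(F2)] If $G$ is normal with covariance $\succeq I/8$ and $f$ is bounded, the $k$th derivatives
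of $x\mapsto\E f(x+G)$ in unit directions are at most $C_k(\E|f(x+G)|^2)^{1/2}$.
\item[(F3)] (Lindeberg) Replacing the $X_j$ by normal vectors with the same covariances changes
$\E f(S)$ by at most $C\sup\|\nabla^3f\|\sum_j\E|X_j|^3$.
\item[(F4)] In \eqref{K}, a normal summand need not be counted in $L$, since it can be divided into
many small ones.
\end{itemize}
By the \emph{halves} of an array we mean those of Lemma~\ref{halves}.

\subsection{Proof of Lemma~\ref{corr}}

Write $t=t_0$ and $\delta=\ve^{102}L$, and let $\bar\nu$ be the restriction of $\nu$ to
$\{|v|>\delta\}$. Then $\int|v|^2d\bar\nu\lesssim\ve^{-102}$. Let $\rho=\rho_t$ and $\Sigma_\delta$
be as in Lemma~\ref{score}.

\paragraph{Approximate periods}
We claim that
\begin{equation}\label{period}
\int\sh^2\,d\bar\nu\lesssim\ve^{-102}.
\end{equation}
Let $W^{(1)}$ be the sum of the first half, smoothed for time $t$, and let $\gamma_1$ be the centered
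normal law with its covariance. Condition on the pairs $(X_j,X_j')$ of the second half, and let $J$
be the set of its indices with $|D_j|>\delta$. With independent fair signs $s_j$ put
$O=W^{(1)}+e^{-t}\sum_Js_jD_j/2$. Let $d_j$ be the norm of the difference of the laws of $O$ given
$s_j=1$ and given $s_j=-1$. Pinsker's inequality and the independence of the signs give
\[
\tfrac18\sum_Jd_j^2\le\sum_J\mathrm I(s_j;O)\le\mathrm I((s_j);O)
\le\KL(\mathcal L(W^{(1)})\,|\,\gamma_1)+C\sum_J|D_j|^2.
\]
In the last step, the mutual information is bounded by the mean relative entropy of the conditional
laws with respect to $\gamma_1$. By Lemma~\ref{score}(c), the entropy on the right is $O(\ve^{-32})$.

Choosing $s_i$ amounts to choosing between $X_i$ and $X_i'$. So $\mu_t$ is a mixture, over the pairs
with index $i\ne j$, of convolutions which have the law of $O-e^{-t}s_jD_j/2$ as a factor. Hence
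$\sh(e^{-t}D_j)\le\E[d_j\,|\,X_j,X_j']$ on $\{|D_j|>\delta\}$. The normal component of $\mu_t$ gives
$\sh(v)\le\sh(e^{-t}v)+|v|$. Taking expectations, and then interchanging the halves, proves
\eqref{period}.

\paragraph{Sampling the cell}
Let $E$ be spanned by the eigenvectors of $\Sigma_\delta$ with eigenvalue at most $\ve$. Let $\Pi$ be
the projection onto $E$, $\Pi^\perp=I-\Pi$ and $m=\dim E$. On $E$, the matrix
$Q=\int(\Pi v)(\Pi v)^\top d\bar\nu$ is at least $(1-\ve)I$. Together with Lemma~\ref{score}(b), this
gives
\begin{equation}\label{mperp}
m\lesssim\ve^{-102},\qquad
\E|\Pi^\perp\rho|^2\le\ve^{-2}\E|\Sigma_\delta\rho|^2\lesssim\ve^{-112}.
\end{equation}
If $m=0$ we take the empty family. Otherwise, expanding the determinant in coordinates in which
$Q=I$ shows that, for $x\in E$,
\begin{equation}\label{det}
\int\det(x,\Pi v_2,\dots,\Pi v_m)^2\,d\bar\nu^{\otimes(m-1)}=(m-1)!\,\det Q\,\ip{x}{Q^{-1}x}.
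\end{equation}
We draw $(v_1,\dots,v_m)$ with density $\det(\Pi v_1,\dots,\Pi v_m)^2/(m!\det Q)$ with respect to
$\bar\nu^{\otimes m}$. Let $(w_k)$ be the basis of $E$ dual to $(\Pi v_k)$. By \eqref{det} and
Cramer's rule, for $f\ge0$,
\begin{equation}\label{sampling}
\E\sum_kf(v_k)\le\frac1{1-\ve}\int|v|^2f\,d\bar\nu,\qquad
\E\sum_k|w_k|^2f(v_k)\le\tr Q^{-1}\int f\,d\bar\nu\le2m\int f\,d\bar\nu.
\end{equation}
The event $\sum_k|v_k|>\ve$ has probability $O(L/\ve)$, and on it we replace the family by the empty
one. This proves (a). Since $\sh\le2$, H\"older's inequality and \eqref{period} give
$\int|v|^2\sh\,d\bar\nu\lesssim L^{2/3}\ve^{-34}$, which proves (b).

\paragraph{Flatness}
Fix a sampled family with $\sum_k|v_k|\le\ve$. Let $p$ be the density of $\mu_t*U$ and
$F(x)=\nabla p(x)+xp(x)$. By averaging over $U$, for any linear map $T$,
\[
\|TF\|_{L^1}\le\E|T\rho|+\|T\|.
\]
Also $\|\partial_{v_k}p\|_{L^1}\le\sh(v_k)$, so that $\|\ip{v_k}{F}\|_{L^1}\le\sh(v_k)+2|v_k|$. Hence
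\[
\|\ip{\Pi v_k}{F}\|_{L^1}\le a(v_k),\qquad a(v):=\sh(v)+\E|\ip{v}{\Pi^\perp\rho}|+3|v|.
\]
By \eqref{period} and \eqref{mperp}, $\int a^2d\bar\nu\lesssim\ve^{-112}$. Now
$\Pi F=\sum_k\ip{\Pi v_k}{F}w_k$. So \eqref{sampling} and the Cauchy--Schwarz inequality bound the
mean of $\|F\|_{L^1}$ over these families by $C(1+m)\ve^{-56}\lesssim\ve^{-158}=\ve^2/L$.

We finish with Ledoux's semigroup argument \cite{Le94}. Let $P_u$ be the Ornstein--Uhlenbeck
semigroup. If $|f|\le1$, then $|\nabla P_uf|\le(2u)^{-1/2}$, and so
\[
\Bigl|\int(P_\tau f-f)\,p\Bigr|=\Bigl|\int_0^\tau\!\!\int\ip{\nabla P_uf}{F}\,dx\,du\Bigr|
\le\sqrt{2\tau}\,\|F\|_{L^1}.
\]
After time $\tau$, the law $\mu_t*U$ has become a mixture of translates of $\mu_{t+\tau}$ by at most
$\ve$. By Lemma~\ref{score}(c) and Pinsker's inequality, its distance from $\gamma$ is
$O(\ve+\sqrt L+L/\sqrt\tau)$. The choice $\sqrt\tau=L/\ve$ proves (c). \qed

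\subsection{Proof of Proposition~\ref{first}}

\paragraph{Smoothing the set}
Order the eigenvectors of $\Theta=\int|v|\,vv^\top d\nu$ by decreasing eigenvalue. For $i\ge0$, let
$\Pi_i$ project onto the span of those with index in $[2^i,2^{i+1})$. Since $\tr\Theta\le4L$, we have
$\|\Pi_i\Theta\Pi_i\|\lesssim2^{-i}L$. Put $c_i=2^{-i/3}\ve L$, and let $B$ be the unit ball of the
norm $|x|_*=\max_i|\Pi_ix|/c_i$. Lemma~\ref{shells} gives \eqref{shell}, also for normal laws with
covariance $\succeq I/4$. For compact convex $A_0$ let
\[
g_{A_0}=(1-\operatorname{dist}_*(\cdot,A_0))_+=\int_0^1\ind_{A_0+uB}\,du.
\]
Then $g_{A\ominus B}\le\ind_A\le g_A$, and the $\gamma$-integrals of these three functions differ by
$O(\ve L)$.

\paragraph{Smoothing the law}
We claim that $|\int g\,d(\mu-\mu_{t_0})|\lesssim\ve L$ for $g=g_{A_0}$. We smooth one half after the
other. Let $\Sigma$ be the covariance of the half to be smoothed. Let $\mu'$ be the current law of the
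other half, and $\gamma'$ the corresponding normal law. By \eqref{K},
$\|\mu'-\gamma'\|_\cC\lesssim L$. Write
\[
H(x)=\int g(x+y)\,\mu'(dy)=H_0(x)+H_1(x),
\]
where $H_0$ comes from $\gamma'$ and $H_1$ from $\mu'-\gamma'$. Then $|\nabla H_0|\lesssim1$ and
$|H_1|\lesssim L$. If $|x-x'|_*\le1$, the difference $g(x+y)-g(x'+y)$ is at most $|x-x'|_*$ in
absolute value. It vanishes unless $x+y$ or $x'+y$ lies in $(A_0+2B)\setminus A_0$. All translates of
this set have $(\mu'+\gamma')$-measure $O(L)$. So $H_1$ is $CL$-Lipschitz for $|\cdot|_*$.

Put $\tilde H=H\circ\Sigma^{1/2}$. For $u\le t_0$ we obtain
\[
|\nabla P_u\tilde H|\lesssim Lu^{-1/2},\qquad|\Pi_i\Sigma^{-1/2}\nabla P_u\tilde H|\lesssim L/c_i.
\]
Let $W_u$ and $\rho_u=\rho_u'+\rho_u''$ belong to the standardized half, as in Lemma~\ref{score}.
Part (a) of that lemma gives $\|\rho_u'\|_{L^2}\lesssim L^{1/2}u^{-1/4}$ and
\[
\|\Pi_i\Sigma^{1/2}\rho_u''\|_{L^2}\lesssim\min\{2^{-i/2}Lu^{-1},\,L^{1/2}u^{-3/4}\}
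\le2^{-3i/8}L^{7/8}u^{-15/16}.
\]
Since $\frac d{du}\E\tilde H(W_{2u})=-2\E\ip{\rho_u}{\nabla P_u\tilde H(W_u)}$, the total change is
at most a constant times
\[
L^{3/2}t_0^{1/4}+\sum_i(L/c_i)\,2^{-3i/8}L^{7/8}t_0^{1/16}\lesssim\ve L.
\]
This proves the claim. Consequently there is a set $A'=A_0+uB$, with $A_0\in\{A,A\ominus B\}$ and
$0<u<1$, such that
\[
|\mu(A)-\gamma(A)|\le|\mu_{t_0}(A')-\gamma(A')|+C\ve L.
\]
Let $\mu^1,\mu^2$ be the laws of the smoothed halves and $\gamma^1,\gamma^2$ the corresponding normal
laws. Then $\mu_{t_0}=\gamma+\chi+\pi$, where
\[
\chi=(\mu^1-\gamma^1)*\gamma^2+\gamma^1*(\mu^2-\gamma^2),\qquad
\pi=(\mu^1-\gamma^1)*(\mu^2-\gamma^2).
\]

\paragraph{The smooth part}
In either term of $\chi$, replace the $X_j$ one at a time by normal vectors $G_j$ with the same
covariances. This gives
\[
\chi(A')=\sum_j\E\bigl[q_j(e^{-t_0}X_j)-q_j(e^{-t_0}G_j)\bigr].
\]
Here $q_j$ is defined like $q$, with $\gamma$ replaced by the law of all other terms of the hybrid
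sum. This law has the form $\gamma_j'*\mathcal N(0,I/8)$, where $\gamma_j'$ still has the factor
$\mathcal N(0,I/8)$. By (F2) and (F3),
$\|\gamma_j'-\mathcal N(0,7I/8)\|\lesssim L+\E|G_j|\lesssim L^{1/3}$. Hence
$|q_j(e^{-t_0}x)-q(x)|\lesssim L^{1/3}|x|^3$. By symmetry, the terms with $G_j$ contribute
$O(\sum_j\E|G_j|^4)=O(L^{4/3})$. Therefore
\begin{equation}\label{smooth}
|\chi(A')|\le\sum_j\E|q(X_j)|+C\ve L.
\end{equation}

\paragraph{The lattice part}
Number the halves so that the first contributes at most one half of
$\int_{|v|\le\ve}|v|^2N\,d\nu$. Apply Lemma~\ref{corr} to this half after standardizing it, and map
the $v_k$ back. From now on $\sh$ refers to $\mu^1$. The covariance of the half is
$I/2+O(L^{2/3})$, so
\begin{equation}\label{cost}
\E\sum_kN(v_k)\le\int_{|v|\le\ve}|v|^2N\,d\nu+C\ve L,\qquad\E\sum_k|v_k|\lesssim L.
\end{equation}
Fix $v\ne0$ and $y$ with $|v|,|y|\le\ve$. With $A_\pm=A'\pm[0,\infty)v$ we have
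$\ind_{A'}=\ind_{A_-}+\ind_{A_+}-\ind_{A'+\R v}$. Let $N_\mp$ be the derivative of
$u\mapsto\gamma(A_\mp\pm uv)$ at $0$, so that $N_-+N_+=N(v)$.

Put $F(u)=\pi(A_--y+uv)$. The $\mu_{t_0}$-measure of $A_--y+uv$ increases with $u$. By (F1), (F2) and
\eqref{K}, its $(\gamma+\chi)$-measure has derivative at most $n_-=N_-+C\ve|v|$ on $[-1,1]$. So
$F(u)+n_-u$ is nondecreasing there, and
\[
\int_{-1}^0F-\frac{n_-}2\le F(0)\le\int_0^1F+\frac{n_-}2.
\]
By (F1), $|F(u+1)-F(u)|\lesssim L(\sh(v)+|v|)$. Up to this error, both integrals equal
$\int_{-1/2}^{1/2}F$. The same argument applies to $A_+$, and $A'+\R v$ is invariant. Hence
\[
\Bigl|\pi(A'-y)-\int_{-1/2}^{1/2}\pi(A'-y-uv)\,du\Bigr|\le\tfrac12N(v)+C\ve|v|+CL\sh(v).
\]
We apply this successively to $v_1,v_2,\dots$, which leads from $\pi(A')$ to $(\pi*U)(A')$. By (F1)
and Lemma~\ref{corr}(c), $\E|(\pi*U)(A')|\lesssim\ve L$. With Lemma~\ref{corr}(b) and \eqref{cost}
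we obtain
\[
|\pi(A')|\le\tfrac14\sum_j\E\bigl[|D_j|^2N(D_j);\,|D_j|\le\ve\bigr]+C\ve L.
\]
The events on which both $|X_j|$ and $|X_j'|$ exceed $\ve$ contribute $O(L^2/\ve^3)$. Otherwise
$|D_j|\le\ve$ implies $N(D_j)\le\bar N(X_j)+\bar N(X_j')$, where $\bar N(x)=N(x)\ind\{|x|\le2\ve\}$.
Since $\E X_j'=0$,
\[
\E|D_j|^2\bar N(X_j)=\E|X_j|^2\bar N(X_j)+\E|X_j|^2\,\E\bar N(X_j).
\]
Together with \eqref{smooth}, this is \eqref{firsteq}. \qed

\subsection{Proofs of Theorem~\ref{main} and Proposition~\ref{least}}

\paragraph{Outline of the proof}
Part (b) follows from (a) and \eqref{gap}. For (a), it suffices to consider a compact convex $A$ with
\begin{equation}\label{near}
|\mu(A)-\gamma(A)|\ge\kappa(L-L^3).
\end{equation}
In Steps 1 and 2, Proposition~\ref{first} shows that almost all of $L$ is spent on one direction, and
that $A$ may be cut down to a thin slab. In Step 3 we condition on the exceptional summands and replace
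the others by a normal vector, which makes the sum smooth across that direction. Steps 4 and 5 find a
lattice span $h\approx2L$. Steps 6 and 7 bound the error by the normal measure of one cell, up to
$o(\omega)$, where $\omega=L-h/2+L^3$. The following quantities are used.
\begin{center}
\begin{tabular}{c|c|c|c|c|c}
$\ve$&$\ell$&$r$&$r_0$&$r_1$&$\zeta$\\\hline
$L^{1/160}$&$\log(1/L)$&$\ve^{1/5}$&$\ve^{1/6}$&$\ve^{1/15}$&$\ve^{1/100}$
\end{tabular}
\end{center}

\paragraph{Step 1: one direction dominates}
Let $A'$ and $N$ be as in Proposition~\ref{first}, and put $\df(x)=\kappa-N(x/|x|)$ for $x\ne0$.
For $R\ge0$ with $\E R^2=\sigma^2$,
\begin{equation}\label{mom}
\E R^3-\sigma^2\E R=\E(R-\sigma)^2(R+\sigma),\qquad R^3\le4\sigma^2R+4(R-\sigma)^2(R+\sigma).
\end{equation}
By \eqref{near}, \eqref{firsteq} and \eqref{NPsi},
$\kappa(L-L')+\sum_j\E|X_j|^2\,\E[|X_j|\df(X_j)]\lesssim\ve L$. With \eqref{mom} this gives
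$\sum_j\E|X_j|^3\df(X_j)\lesssim\ve L$. So some unit vector $e_1$ has $\df(e_1)\lesssim\ve$.
Lemma~\ref{sections}(c) then yields $\gamma(A')\lesssim\sqrt\ve$ and $\lambda(e_1)\lesssim\ve L$.

Let $e_0$ minimize $\lambda$, and put $\Lambda=\lambda(e_0)+L^3\lesssim\ve L$. The triangle inequality
for angles gives
\begin{equation}\label{angle}
L\sin^2\angle(e,e_0)\lesssim\lambda(e)\qquad\text{for all unit vectors }e.
\end{equation}
Since $N$ is a seminorm, $\df(e_0)\lesssim\sqrt\ve$.

\paragraph{Step 2: negligibility of the caps}
We show that the parts of $A$ in $\{|\ip x{e_0}|>r_0\}$ have $(\mu+\gamma)$-measure $o(\Lambda)$.
By symmetry it suffices to treat the upper one.

Put $\hat A=A+B$, so that $\gamma(\hat A)\lesssim\sqrt\ve$ by \eqref{shell}. Let $\gamma^\perp$ be the
standard normal law on $e_0^\perp$. Let $C_y$ and $V$ be the projections onto $e_0^\perp$ of
$\hat A\cap\{\ip x{e_0}\ge y\}$ and $\hat A\cap\{|\ip x{e_0}|\le r\}$. Since $A'\subset\hat A$,
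Lemma~\ref{sections}(a) gives
\[
1-\gamma^\perp(V)\lesssim\df(e_0)/r^2=o(1),\qquad
\gamma^\perp(V\cap C_{2r})\lesssim\gamma(\hat A)/r=o(1).
\]
By Pr\'ekopa's theorem, $y\mapsto\gamma^\perp(C_y)$ is log-concave. It is at least $1/2$ at $-r$ and
at most $1/4$ at $2r$, so $\gamma^\perp(C_{r_0/3})\le L^{10}$. This settles the normal measure of the
cap, and for $d=1$ it shows that the cap is empty.

For $d\ge2$, project the array onto $e_0^\perp$. Its Lyapunov ratio is then at most $\Lambda$. Apply
Proposition~\ref{first} to the projected array and the set $C_{r_0}$. This produces sets $B^\perp$ and
$C'\subset C_{r_0}+B^\perp$. It remains to show that the functions $N,q$ of $C'$ satisfy
$N(x)=o(|x|)$ and $q(x)=o(|x|^3)$.

By convexity, both $C'$ and $(C'+V)/2$ lie in $C_{r_0/3}+B^\perp$, which has measure $o(1)$ by
\eqref{shell}. Fix $R\ge1$ and a unit vector $w\perp e_0$, and consider the lines parallel to $w$.
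Outside a set of lines of measure $o(1)$, the section of $V$ contains $[-1,1]$. If such a line meets
$C'$ within $[-R,R]$, its section of $(C'+V)/2$ has normal measure at least $\varphi(R)$. So these
lines have measure $o(1)$ as well, and $N(w)\le2\varphi(R)+o(1)$. By (F2), $q(x)=o(|x|^3)$ for
$|x|\le R$, and $|q(x)|\lesssim|x|^2\le|x|^3/R$ otherwise. As $R$ is arbitrary, the claim follows.

From now on $A$ is replaced by $A\cap\{|\ip x{e_0}|\le r_0\}$. This changes the error by
$o(\Lambda)$, so that
\begin{equation}\label{near2}
|\mu(A)-\gamma(A)|\ge\kappa L-C\ve L.
\end{equation}

\paragraph{Step 3: conditioning on the exceptional summands}
Put $\theta=\Lambda/\zeta$, so that $\theta\lesssim\ve^{0.99}L$. Given Borel sets $\Omega_j$, let
\[
R_j=\bigl(X_j-\E[X_j\,|\,X_j\in\Omega_j]\bigr)\ind\{X_j\in\Omega_j\},\qquad
\Sigma_R=\sum_j\Cov R_j,\qquad Q=\Sigma_R+L^2I,
\]
and write $|x|_Q=|Q^{-1/2}x|$. Start with $\Omega_j=\R^d$, remove from each $\Omega_j$ the points at
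which $|R_j|_Q>\theta$, and repeat. In each round, $Q$ decreases at least by the second moment matrix of
the removed values of the $R_j$. By concavity, $\log\det Q$ then decreases at least by $\theta^2$ times
the total probability removed. We pass to the intersections of the sets over all rounds. The
covariances converge, and so does the conditional mean whenever the limiting set has positive
probability. So in the limit $|R_j|_Q\le\theta$ almost surely.

Call $X_j$ \emph{exceptional} if $X_j\notin\Omega_j$. Let $\mathcal F$ record which summands are
exceptional, together with their values. Then $M_j=X_j-R_j$ equals $\E[X_j\,|\,\mathcal F]$. The $M_j$
form an array with covariance $\Sigma_M=I-\Sigma_R$, and $\sum_j\E|M_j|^3\le L$.

Let $p_j=P(X_j\notin\Omega_j)$, and let $\upsilon$ be the trace of $\Sigma_M$ on $e_0^\perp$. The
bound on the decrease of $\log\det Q$ gives
\[
\theta^2\sum_jp_j\le\log(1+L^{-2})\tr\Sigma_M\lesssim\ell(1+\upsilon).
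\]
For the components orthogonal to $e_0$ we have
$\E|M_j^\perp|^2\lesssim p_j^{1/3}(\E|X_j^\perp|^3)^{2/3}$. This follows from H\"older's inequality and
$\E X_j=0$ if $p_j\le1/2$, and from Jensen's inequality otherwise. Summing, we get
$\upsilon^3\lesssim\Lambda^2\sum_jp_j\lesssim\ell\zeta^2(1+\upsilon)$, and so
\[
\upsilon\le\sqrt\zeta.
\]
Let $e$ be a unit eigenvector of $\Sigma_M$ for its largest eigenvalue, which we write as $1-s_0^2$.
The other eigenvalues have sum at most $\upsilon$. Therefore $Q'=\Sigma_R+L^2ee^\top$ satisfies
$Q\preceq2Q'$. Splitting $R_j$ along $e$, and the rest along $e_0$, we find
\[
\sum_j\E|R_j|_{Q'}^3\lesssim\sum_j\E\Bigl[\frac{|\ip{R_j}e|^3}{(s_0^2+L^2)^{3/2}}
+|\ip{R_j}{e_0}|^3+|R_j^\perp|^3\Bigr]\lesssim\theta+\Lambda\lesssim\theta.
\]
Let $g$ be an independent standard normal variable. Let $\mathcal D$ be the $\|\cdot\|_\cC$-distance
between $\mathcal N(0,Q')$ and the conditional law of $\sum_jR_j+Lge$ given $\mathcal F$. Given
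$\mathcal F$, the $R_j$ are independent and centered. Let $\xi$ be the Hilbert--Schmidt distance from
$I$ of the conditional covariance, standardized by $Q'$. Then
$\E\xi^2\le\sum_j\E|R_j|_{Q'}^4\lesssim\theta^2$. By \eqref{K}, (F4) and Pinsker's inequality,
$\mathcal D\lesssim\xi+\sum_j\E[|R_j|_{Q'}^3\,|\,\mathcal F]$; this is trivial if $\xi>1/2$. The terms
of the last sum are independent and $O(\theta^3)$. Hence
\begin{equation}\label{D}
\E\mathcal D^2\lesssim\theta^2.
\end{equation}
Put $S'=\sum_jM_j+G$ with an independent $G\sim\mathcal N(0,\Sigma_R)$.

Suppose that $s_0^2\ge1/2$. Then $\Sigma_R\succeq I/2$, and the argument for \eqref{D} works without
$Lge$. So $\mu(A)=P(S'\in A)+O(\theta)$. By (F2) and (F3), $P(S'\in A)=\gamma(A)+O(\sqrt{r_0}L)$,
which contradicts \eqref{near2}.

Thus $s_0^2<1/2$ and $\sin^2\angle(e,e_0)\le2\upsilon$. In particular, the sections of $A$ parallel to
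$e$ have length $O(r_0)$. We write $M_j=x_je+w_j$ with $w_j\perp e$, and $\sigma_j^2=\E x_j^2$. Then
\[
S'=Ye+Z,\qquad Y=\sum_jx_j+\ip Ge,\qquad Z=w+G^\perp,\qquad w=\sum_jw_j.
\]
Here $\ip Ge$ has variance $s_0^2$ and is independent of $G^\perp$, whose covariance on $e^\perp$ is
at least $I/2$. Moreover
\begin{equation}\label{uncorr}
\sum_j\E x_jw_j=0,\qquad\E|w|^2\le\upsilon.
\end{equation}
For $|H|\le1$ let
\[
g_H(t)=\E[e^{itY}H(Z)]=\E[e^{itY}\tilde H(w)],\qquad\tilde H(y)=\E H(y+G^\perp).
\]
By (F2), $\tilde H$ has bounded derivatives of every order.

\paragraph{Step 4: the frequencies that matter}
Let $f$ and $f_j$ be the characteristic functions of $Y$ and $x_j$, and let $\nu_1$ be the measure
$\nu$ of the array $(x_j)$. Put
\[
\psi(t)=\tfrac12s_0^2t^2+\tfrac12\sum_j(1-|f_j(t)|^2)=\tfrac12s_0^2t^2+\int(1-\cos tv)\,d\nu_1.
\]
Then $|f|\le e^{-\psi}$, and $\sqrt\psi$ is subadditive. We first show that
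\begin{equation}\label{mid}
|g_H(t)|\lesssim L^{10}\qquad\text{if }\psi(t)\ge\ell^2.
\end{equation}
This is clear if $s_0^2t^2\ge\ell^2$. Otherwise fix an absolute $k$ with $\zeta^{k/4}\le L^{10}$.
Divide the indices into $k$ groups, each contributing at least $\ell^2/(4k)$ to $\psi(t)$. The $k$th
mixed difference of $\tilde H$ at $0$, with the group sums of the $w_j$ as increments, has mean
absolute value $O(\upsilon^{k/2})$. One of its terms is $\tilde H(w)$. Every other term omits a group,
so its product with $e^{itY}$ has expectation at most $e^{-\ell^2/(4k)}$ in absolute value. This proves
\eqref{mid}.

Next, for $y\ge0$,
\[
y^2+y\sin y-\frac{y^3}{2\pi}+c(y-3\pi)_+^3\le C(1-\cos y),
\]
because the left side vanishes to second order at $0$ and at $2\pi$, and is negative for $y\ge3\pi$.
Let $T>0$ be a critical point of $\psi$, and put $h=2\pi/T$ and $L_x=\sum_j\E|x_j|^3$. We integrate
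the last inequality at $y=T|v|$. We also use $|x-x'|^3\le(x-x')^2(|x|+|x'|)$ and \eqref{mom}. This gives
\begin{equation}\label{span}
h+c\int(|v|-\tfrac32h)_+^3\,d\nu_1+\sum_j\E(|x_j|-\sigma_j)^2(|x_j|+\sigma_j)\le2L_x+Ch^3\psi(T).
\end{equation}
Further,
\[
0\le1-\psi''(t)=\int v^2(1-\cos tv)\,d\nu_1\lesssim\min\{L|t|,\;L^{2/3}\psi(t)^{1/3}\}.
\]
So positive critical points are at least $c/L$. By \eqref{span}, those with $\psi\le4\ell^2$ are at
least $(1-o(1))\pi/L$. Also, every $t$ with $\psi(t)\le4\ell^2$ lies within $5\ell$ of a critical point
at which $\psi$ is not larger. There are two cases.
\begin{itemize}
\item[(I)] There is a critical point in $(0,1.5\pi/L]$ with $\psi\le\ell^2$. Let $T$ be the smallest.
On $[-1.25T,1.25T]$ we then have $\psi\ge\ell^2$, except within $5\ell$ of $0$ and $\pm T$. For $t>T$
this follows by applying the preceding remarks to $t-T$. Moreover
$\psi(T+s)=\psi(T)+s^2/2+O(\sqrt L)$ for $|s|\le5\ell$.
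\item[(II)] There is none. Let $T=1.4\pi/L$. Then $\psi\ge\ell^2$ on $[5\ell,T]$.
\end{itemize}
In both cases we put $h=2\pi/T$, which is of order $L$.

\paragraph{Step 5: a first pass}
Let $m$ be the majorant of Lemma~\ref{beurling} with parameter $\eta$, and put
\[
m_{a,b}(u)=m((u-b)/h)+m((a-u)/h)-1.
\]
Let $a(z),b(z)$ be the endpoints of $\{u:ue+z\in A\}$. We take them in increasing order if
$\mu(A)\ge\gamma(A)$, and in decreasing order otherwise. The corresponding sign is denoted by $\pm$.
All functions of $a(z),b(z)$ are set to $0$ where the section is empty. Then
$m_A(ue+z)=m_{a(z),b(z)}(u)$ satisfies $m_A\ge\pm\ind_A$, and so
\begin{equation}\label{maj}
|\mu(A)-\gamma(A)|\le\E m_A(S)\mp\gamma(A).
\end{equation}
Since $\hat m$ has bounded support, $-m'=k_0*\mathcal N(0,L^2/h^2)$ for a function $k_0$ with
$|k_0(y)|\lesssim(1+y^2)^{-1}$. Thus
\begin{equation}\label{mix}
m_A(x)=\int\E F_{hy}(x+Lge)\,k_0(y)\,dy,\qquad
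F_y(ue+z)=\ind\{u\le b+y\}+\ind\{u\ge a-y\}-1.
\end{equation}
Each $F_y$ is a signed sum of three indicators of convex sets, and it vanishes outside
$A+[-|y|,|y|]e$. By \eqref{D}, $\E m_A(S)=\E m_A(S')+O(\theta)$. Fourier inversion gives
\begin{equation}\label{inv}
\E m_A(S')=\frac1{2\pi}\int_{|t|\le1.25T}\E[e^{itY}H_t(Z)]\,dt,\qquad
H_t(z)=\hat m_{a(z),b(z)}(t).
\end{equation}
For $\eta=0$ the range is $|t|\le T$. By Lemma~\ref{beurling},
\begin{equation}\label{Ht}
|H_t|\lesssim|b-a|+h\lesssim r_0,\qquad
|H_t|\le h(\eta c_1+CL\ell)\quad\text{if }\bigl||t|-T\bigr|\le5\ell.
\end{equation}
By (F3), the range $|t|\le5\ell$ contributes $\int m_A\,d\gamma+O(\ell^4r_0L)$ to \eqref{inv}. Also
$\int m_A\,d\gamma\mp\gamma(A)\le\kappa h(\frac12-\eta c_1)$. In case (II), with $\eta=0$,
\eqref{mid} therefore bounds the error by $\kappa L/1.4+o(L)$. This contradicts \eqref{near2}, so we are
in case (I).

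Near $\pm T$ we use $|g_H|\le e^{-\psi}+C\sqrt\upsilon$ and obtain
\[
|\mu(A)-\gamma(A)|\le\tfrac12\kappa h-\kappa h\eta c_1(1-e^{-\psi(T)})
+C\eta\ell\zeta^{1/4}L+C\ve^{1/7}L.
\]
We compare this with \eqref{near2} for $\eta=0$ and for $\eta=1$, using $h\le2L+C\ell^2L^3$ from
\eqref{span}. With $\omega=L-h/2+L^3$, the result is
\begin{equation}\label{small}
\omega\lesssim\ve^{1/7}L,\qquad\psi(T)\le\zeta^{1/5},\qquad s_0\le L.
\end{equation}
Now \eqref{span} shows that
\begin{equation}\label{deficit}
0\le\lambda(e)\le L-L_x\le\omega-L^3+o(L^3).
\end{equation}
Here we used $|X|^3-|\ip Xe|^3\ge|X|\,|X-\ip Xee|^2$ and Jensen's inequality. In particular
$L^3\le\Lambda\lesssim\omega$. The same elementary inequality gives
$\sum_j\E|M_j||w_j|^2\le L-L_x$. Moreover, each of the sums
\begin{equation}\label{sums}
\begin{gathered}
\sum_j\E(|x_j|-\sigma_j)^2(|x_j|+\sigma_j),\qquad\sum_j\E[|x_j|^3;|x_j|>2h],\\
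\sum_{\sigma_j>2h}\sigma_j^3,\qquad\sum_j\E(|x_j|+\sigma_j+|w_j|)|w_j|^2
\end{gathered}
\end{equation}
is $O(\omega)$. For the first three, use \eqref{span} and Jensen's inequality for the convex function
$(|x|-\frac32h)_+^3$. For the last, note that either $\sigma_j\le2|M_j|$ or
$\sigma_j|w_j|^2\le(|x_j|-\sigma_j)^2(|x_j|+\sigma_j)$.

We can now improve the comparison of $S$ and $S'$. By \eqref{angle}, \eqref{small} and
\eqref{deficit}, $\ip{\Sigma_Re_0}{e_0}\lesssim\ve^{1/7}$. Since $|R_j|\le L$, Bernstein's inequality
shows that the $e_0$-coordinates of $\sum_jR_j$, $G$ and $Lge$ exceed $r_1$ in absolute value with
probability $O(L^{10})$. For $|y|\le r_1$, therefore, only the event
$\{|\ip{\sum_jM_j}{e_0}|\le4r_1\}$ matters for $F_y$. Its probability is at most
$P(|\ip S{e_0}|\le5r_1)+CL^{10}\lesssim r_1$. By \eqref{D}, \eqref{mix} and the Cauchy--Schwarz
inequality,
\begin{equation}\label{SS}
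|\E m_A(S)-\E m_A(S')|\lesssim\theta\sqrt{r_1}+\theta L/r_1=o(\Lambda)=o(\omega).
\end{equation}

\paragraph{Step 6: expansions at $0$ and at $T$}
Put
\[
k_3=\sum_j\E x_j^3,\qquad k_4=-2\sum_{\sigma_j\le2h}\sigma_j^4,\qquad
p(u)=\varphi(u)\Bigl[1+\frac{k_3}6(u^3-3u)+\frac{k_4}{24}(u^4-6u^2+3)\Bigr],
\]
and $f_p(t)=\int e^{itu}p(u)\,du$. By \eqref{sums} and the Cauchy--Schwarz inequality,
$\sum_j\E|x_j^2-\sigma_j^2|(|x_j|+\sigma_j)\lesssim\sqrt{\omega L}$. Hence
\[
|k_3|\lesssim\sqrt{\omega L}=o(L),\qquad
\sum_{\sigma_j\le2h}\bigl(\E[x_j^4;|x_j|\le2h]-3\sigma_j^4\bigr)=k_4+o(L^2).
\]
By \eqref{mom}, \eqref{deficit} and \eqref{sums}, $\sum_{\sigma_j\le2h}\sigma_j^3=(1+o(1))h/2$. Since
$\sum_j\sigma_j^2\le1$, it follows that
\begin{equation}\label{k4}
k_4=-\varrho h^2,\qquad\tfrac12-o(1)\le\varrho\le2+o(1).
\end{equation}
We expand $\sum_j\log f_j$ to fourth order. The values $|x_j|>2h$ and the indices with $\sigma_j>2h$
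go into the remainder by \eqref{sums}. For $|t|\le5\ell$ this gives
\begin{equation}\label{edge}
|f(t)-f_p(t)|\lesssim(\omega+o(L^2))(1+|t|)^Ce^{-t^2/2}.
\end{equation}
We claim that, for $|H|\le1$ and $|s|\le5\ell$,
\begin{align}
g_H(s)&=f(s)\,g_H(0)+O(\ell^C\omega),\label{low}\\
g_H(T+s)&=f_p(s)\,g_H(T)+O(L^c\sqrt{\omega/L}).\label{peak}
\end{align}

To treat both together, write $t=t_*+s$ with $t_*\in\{0,T\}$. Let $\alpha_j=\arg f_j(t_*)$, and
define $\vartheta_j$ by $e^{it_*x_j}=e^{i\alpha_j}(1+\vartheta_j)$. Then
\[
\re\vartheta_j=-\tfrac12|\vartheta_j|^2,\qquad
\E\vartheta_j=|f_j(t_*)|-1=-\tfrac12\E|\vartheta_j|^2,\qquad\sum_j\E|\vartheta_j|^2\le4\psi(t_*).
\]
Put $\tau_j=|\vartheta_j|+|w_j|$ and $\mathbf g=\E[e^{itY}\nabla\tilde H(w)]$, and let
\[
\Gamma_j(y)=e^{i\alpha_j}\E\bigl[e^{it(Y-x_j)}\tilde H(w-w_j+y)\bigr].
\]
Then $g_H(t)=\E[e^{isx_j}(1+\vartheta_j)\Gamma_j(w_j)]$, and the same formula with $\nabla\Gamma_j$
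gives $\mathbf g$. As $x_j$ and $w_j$ are centered,
\begin{equation}\label{Gam}
|\Gamma_j(0)-g_H(t)|+|\nabla\Gamma_j(0)-\mathbf g|\lesssim\ell^2\sigma_j^2+\E\tau_j^2.
\end{equation}

\emph{The case $t_*=0$.} Here $\vartheta_j=0$ and $|f_j'/f_j|\lesssim\ell\sigma_j^2$. The variables
$y_j=(ix_j-f_j'/f_j)e^{isx_j}$ are centered, so
\[
g_H'-\frac{f'}fg_H=\sum_j\E\bigl[y_j(\Gamma_j(w_j)-\Gamma_j(0))\bigr]
=\sum_j\E[y_jw_j]\cdot\nabla\Gamma_j(0)+O(\omega).
\]
Since $\E w_j=0$,
\[
|\E y_jw_j-i\E x_jw_j|\lesssim\ell^2\,
\E\bigl[(|x_j^2-\sigma_j^2|+\min\{|x_j|^3,x_j^2\}+\sigma_j^2|x_j|)\,|w_j|\bigr].
\]
By \eqref{sums}, $\sum_j(\sigma_j^5+\E\min\{|x_j|^5,|x_j|^3\})\lesssim L^3+\omega\lesssim\omega$. So
the Cauchy--Schwarz inequality and \eqref{sums} bound the sum of the right sides by $C\ell^2\omega$.
They do the same for $\sum_j|\E x_jw_j|(\ell^2\sigma_j^2+\E|w_j|^2)$. By \eqref{Gam}, what remains is
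$i\sum_j\E[x_jw_j]\cdot\mathbf g$, which vanishes by \eqref{uncorr}. Thus
$(g_H/f)'=O(\ell^2\omega/|f|)$. As $|f(s)|$ is of order $e^{-s^2/2}$, integration gives \eqref{low}.

\emph{The case $t_*=T$.} Put $\Xi=\sum_j\E(|x_j|+\sigma_j)\tau_j^2$. Splitting at $2h$ and using
\eqref{sums}, \eqref{small} and $L\lesssim\sqrt{\omega/L}$, we get
\[
\Xi\lesssim\omega+L\psi(T)+\sqrt{\psi(T)\,\omega/L}\lesssim L^c\sqrt{\omega/L}.
\]
In $g_H'=-s_0^2t\,g_H+i\sum_j\E[x_je^{isx_j}(1+\vartheta_j)\Gamma_j(w_j)]$ we insert
\[
e^{isx_j}(1+\vartheta_j)\Gamma_j(w_j)=(e^{isx_j}+\vartheta_j)\Gamma_j(0)+w_j\cdot\nabla\Gamma_j(0)
+O(\ell|x_j|\tau_j+\tau_j^2).
\]
By \eqref{Gam}, \eqref{uncorr} and $\sum_j\sigma_j^4\le L^{4/3}$,
\[
g_H'=\Bigl(-s_0^2t+i\sum_j\E x_je^{isx_j}+i\sum_j\E x_j\vartheta_j\Bigr)g_H
+O\bigl(\ell^3(\Xi+\sqrt{L\Xi}+L^{4/3})\bigr).
\]
Here $i\sum_j\E x_je^{isx_j}=-s(1-s_0^2)+O(\ell^3(|k_3|+\omega+L^2))$. Since
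\[
0=\psi'(T)=s_0^2T+\sum_j|f_j(T)|\,\E[x_j\im\vartheta_j],
\]
we also have $i\sum_j\E x_j\vartheta_j=s_0^2T+O(\Xi)$. Altogether
$g_H'=-s\,g_H+O(L^c\sqrt{\omega/L})$, with a smaller $c$. Integration gives \eqref{peak} with
$e^{-s^2/2}$ in place of $f_p(s)$, and the difference of these two is absorbed by the error.

\paragraph{Step 7: selection of the least favorable section}
Take $\eta=L\ell$, and let $\am(Z)=\E[e^{iTY}\,|\,Z]$. For complex $\am$ with $|\am|\le1$ put
\[
p_\am(u)=p(u)\bigl(1+2\re(\am e^{-iTu})\bigr),\qquad
\mathcal E(a,b,\am)=\int m_{a,b}\,p_\am\,du-\Phi(b)+\Phi(a).
\]
We insert \eqref{mid} and \eqref{edge}--\eqref{peak} into \eqref{inv}, and use \eqref{Ht}. The error
from \eqref{low} is $O(r_0\ell^C\omega)$. The error from \eqref{peak} is
$O(\ell^2L^c\sqrt{L^3\omega})$. Both are $o(\omega)$. By (F2), (F3) and \eqref{sums},
$\pm\gamma(A)=\E[\Phi(b(Z))-\Phi(a(Z))]+O(r_0\omega)$. With \eqref{maj} and \eqref{SS} we arrive at
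\begin{equation}\label{model}
|\mu(A)-\gamma(A)|\le\E\bigl[\mathcal E(a,b,\am)+o(L^2)\,|b-a|\bigr]+o(\omega),
\end{equation}
where $a,b,\am$ are evaluated at $Z$. We bound the integrand pointwise.

Let $I_b=\int m((u-b)/h)p(u)\,du$ and $J_b=2\int m((u-b)/h)p(u)e^{-iT(u-b)}du$. By Parseval's formula
and Lemma~\ref{beurling}, $J_b=\eta c_1hp(b)+O(h^2)$. By Poisson summation, for real $y$,
\[
h\sum_{k\in\mathbb Z}m(k+y)\,p(b+h(k+y))=I_b+\re(e^{2\pi iy}J_b)+O(L^{10}).
\]
The higher harmonics are negligible because $\hat m$ vanishes for $|s|\ge5\pi/2$, and for the same
reason the formula may be differentiated in $y$. At $y=0$ the values of $m$ and $m'$ are known, and the
Euler--Maclaurin formula gives
\[
I_b+\re J_b=\int_{-\infty}^bp+\frac h2p(b)+\frac{h^2}{12}p'(b)+O(h^4),\qquad
|\im J_b|\lesssim h^2(|b|+h).
\]
Moreover $\int m((u-b)/h)p_\am(u)\,du=I_b+\re(z_bJ_b)$ with $z_b=\am e^{-iTb}$. The endpoint $a$ is
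treated in the same way after the reflection $u\mapsto-u$, which changes the sign of $k_3$.

If $|a|>1$ or $|b|>1$, then both exceed $1/2$ in absolute value, and the integrand in \eqref{model} is
at most $h\varphi(1/2)+o(L)$. Now let $|a|,|b|\le1$. Then $\re J_b\ge c\ell L^2$. Since
$1-\re z_b\ge|1-z_b|^2/2$,
\[
\re(z_bJ_b)\le\re J_b-c\ell L^2|1-z_b|^2+CL^2(b^2+L^2).
\]
We add the contributions of both endpoints and use $|1-z_a|+|1-z_b|\ge|1-e^{iT(b-a)}|$. The constant
terms $\pm k_3\varphi(0)/6$ cancel, and the integrand in \eqref{model} is at most
\begin{multline*}
\varphi(0)\Bigl[h\Bigl(1+\frac{k_4}8\Bigr)+\Bigl(\frac{k_4}8-\frac{h^2}{12}\Bigr)(b-a)\Bigr]
-\frac h2\bigl(2\varphi(0)-\varphi(a)-\varphi(b)\bigr)\\
-c\ell L^2|1-e^{iT(b-a)}|^2+o\bigl(L(a^2+b^2)+L^3\bigr).
\end{multline*}
This is below $\varphi(0)(h-h^3)$ unless $|a|,|b|\lesssim L$ and $(b-a)/h=k+o(1)$ for an integer $k$.
In that case $a^2+b^2\ge(b-a)^2/2$ and \eqref{k4} give the bound
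\begin{equation}\label{kcases}
\varphi(0)\,h\Bigl[1-h^2\Bigl(\frac{\varrho(k+1)}8+\frac k{12}+\frac{k^2}8\Bigr)\Bigr]+o(L^3).
\end{equation}
For $\frac12\le\varrho\le2$, the inner bracket equals $\frac1{24}$ if $k=-1$. It is at least
$\frac1{16}$ if $k\ge0$, and at least $\frac1{12}$ if $k\le-2$. So the integrand in \eqref{model} never
exceeds $\varphi(0)(h-h^3/24)+o(L^3)$.

Finally, $h/2=L-(\omega-L^3)=(1+o(1))L$, and the caps removed in Step 2 cost $o(\omega)$. For the
original set $A$ we conclude that
\[
|\mu(A)-\gamma(A)|\le\kappa\bigl(L-\tfrac16L^3\bigr)-(\kappa-o(1))(\omega-L^3)+o(L^3).
\]
By \eqref{deficit}, $\omega-L^3\ge\lambda(e)-o(L^3)$. This proves \eqref{maineq} and
Proposition~\ref{least}. \qed

\section{Auxiliary Results}\label{auxsec}

\subsection{Splitting an array}

\begin{Lem}\label{halves}
A standardized array with Lyapunov ratio at most $8L$ can be divided into two parts whose covariances
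satisfy $\|\Sigma_i-I/2\|\lesssim L^{2/3}$. In particular $I/4\preceq\Sigma_i\preceq I$, and
standardizing a part multiplies its Lyapunov ratio by at most $8$.
\end{Lem}

\begin{proof}
For independent fair signs $s_j$,
$\E\|\sum_js_j\Cov X_j\|_{\rm HS}^2\le\sum_j(\E|X_j|^2)^2\le(8L)^{4/3}$. Divide the array according to
a choice of signs which does not exceed the mean.
\end{proof}

\subsection{Sections and shells of convex sets}

\begin{Lem}\label{sections}
Let $A$ be a convex body, let $e,e'$ be unit vectors, and put $\df(e)=\kappa-N(e)$.
\begin{itemize}
\item[(a)] $N$ is a seminorm and $N(e)=\E[\varphi(a)+\varphi(b)]$. Here $[a,b]=\{u:ue+Z\in A\}$, the
vector $Z$ is standard normal on $e^\perp$, and $a=b=\infty$ for an empty section.
\item[(b)] The bounds \eqref{NPsi} hold.
\item[(c)] $\gamma(A)\lesssim\sqrt{\df(e)}$ and $\sin^2\angle(e,e')\lesssim\df(e)+\df(e')$.
\end{itemize}
\end{Lem}

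\begin{proof}
(a) follows from the definition and from Cauchy's projection formula.

(b) The third derivative of $u\mapsto\gamma(A-ue)$ at $0$ is $\E[\varphi''(a)-\varphi''(b)]$. We have
\[
0\le\varphi''(u)-\varphi''(0)\le\min\{3(\varphi(0)-\varphi(u)),\,3\kappa/4\}.
\]
So this derivative is at most $\min\{3\df(e),3\kappa/4\}$ in absolute value, and the second bound holds
for all translates of $A$. For $x=|x|e$ it follows that $|q(x)|\le\kappa|x|^3/8$ and
$|q(x)|\le\frac12\df(e)|x|^3+C|x|^4$.

(c) The first bound holds because $\Phi(b)-\Phi(a)\lesssim\min\{1,|a|\}+\min\{1,|b|\}$, while
$\varphi(0)-\varphi(u)$ is of order $\min\{1,u^2\}$. For the second we may assume that
$\delta=\df(e)+\df(e')$ is small and that $e'\ne\pm e$. Cut $A$ by planes parallel to the span of
$e,e'$. In this span, let $w\perp e$ and $w'\perp e'$ be unit vectors. By Markov's inequality, the planar
section has $\df(e)+\df(e')\le2\delta$ with probability at least $1/2$. By (a), it then contains points
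within $O(\sqrt\delta)$ of $u_1w$, $-u_2w$ and $u_3w'$, for some $u_i\in[1,2]$. These points span a
triangle of area at least $|\sin\angle(e,e')|-C\sqrt\delta$ in a fixed bounded region. Now use
$\gamma(A)\lesssim\sqrt\delta$.
\end{proof}

\begin{Lem}[cf.\ \cite{Li26}]\label{shells}
Let $B$ be the sum of centered balls of radii $c_i$ in mutually orthogonal subspaces of dimensions
$d_i$. For every convex $A$ and every normal law with covariance $\succeq I/4$, the set
$(A+B)\setminus(A\ominus B)$ has measure $O(\sum_ic_id_i^{1/4})$.
\end{Lem}

\begin{proof}
In $\R^k$, the outer and inner shells of width $c$ of a convex set have standard normal measure
$O(ck^{1/4})$; see \cite{Ba93} and \cite[Prop.~1.1, Thm.~1.2]{Ra19}. Add or subtract one ball at a time,
and apply this bound to the sections parallel to its subspace. A normal law as in the statement is a
mixture of translates of $\mathcal N(0,I/4)$.
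\end{proof}

\subsection{The score of a smoothed sum}

Let $p_t$ be the density of $\mu_t$. Put $\rho_t=\nabla\log(p_t/\varphi_d)(W_t)$ and
$\sigma^2=e^{2t}-1$, as well as $\Sigma_\delta=\int_{|v|\le\delta}vv^\top d\nu$ and
$\Theta=\int|v|\,vv^\top d\nu$.

\begin{Lem}\label{score}
For a standardized array with Lyapunov ratio at most $64L$, the following holds.
\begin{itemize}
\item[(a)] $\rho_t=\rho_t'+\rho_t''$, where for every matrix $T$
\[
\E|\rho_t'|^2\lesssim L/\sigma,\qquad\E|\rho_t''|^2\lesssim L/\sigma^3,\qquad
\E|T\rho_t''|^2\lesssim L\|T\Theta T^\top\|/\sigma^4.
\]
\item[(b)] $\E|\Sigma_\delta\rho_t|^2\lesssim L/\delta+L\delta^3/\sigma^6$ for $0<\delta\le\sigma$.
\item[(c)] $\KL(\mu_t\,|\,\gamma)\lesssim L+L^2/t$.
\end{itemize}
\end{Lem}

\begin{proof}
We have $W_t=e^{-t}(S+\sigma G)$, and Gaussian integration by parts gives
\begin{equation}\label{scoreid}
e^t\rho_t=\E[S-G/\sigma\,|\,W_t],\qquad\E[G/\sigma\,|\,W_t]=e^{-t}(W_t-\rho_t).
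\end{equation}
Let $0<\delta\le\sigma$, $I_j=\ind\{|D_j|\le\delta\}$, $u=|v|^2/\sigma^2$ and
$\mathcal Z(v)=\exp(\ip vG/\sigma-u/2)$. The pairs $(S,D_j)$ and $(S+D_j,-D_j)$ have the same law. A
shift of $G$ therefore shows that $\E[I_jD_j(1+\mathcal Z(D_j))\,|\,W_t]=0$. Also
$S+\sum_jD_j=\sum_jX_j'$ is centered and independent of $W_t$. Hence
\[
\E[S\,|\,W_t]=\E\Bigl[\sum_j\xi_j\,\Big|\,W_t\Bigr],\qquad
\xi_j=\tfrac12I_jD_j(\mathcal Z(D_j)-1)-(1-I_j)D_j.
\]
Given $G$, the $\xi_j$ are independent. So $\xi=\sum_j(\xi_j-\E[\xi_j\,|\,G])$ satisfies
$\E|\xi|^2\le\sum_j\E|\xi_j|^2\lesssim L/\delta$. Since $\nu$ is symmetric,
\[
\sum_j\E[\xi_j\,|\,G]=\frac{\Sigma_\delta G}\sigma+b,\qquad b=\int_{|v|\le\delta}v\,r(v)\,d\nu,\qquad
r(v)=e^{-u/2}\sinh\frac{\ip vG}\sigma-\frac{\ip vG}\sigma.
\]
Here $\E r(v)^2=\sinh u-u\le u^3$ for $u\le1$. With $\Gamma=I-\Sigma_\delta$, \eqref{scoreid} becomes
\begin{equation}\label{scoredec}
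e^t\rho_t=\E[\xi+b-\Gamma G/\sigma\,|\,W_t].
\end{equation}

(a) Take $\delta=\sigma$ and $\rho_t'=e^{-t}\E[\xi\,|\,W_t]$. Then
$b-\Gamma G/\sigma=\int v\,\tilde r(v)\,d\nu$ with $\E\tilde r(v)^2\le\min\{u,u^3\}$. Testing against
unit vectors, the Cauchy--Schwarz inequality gives
\[
\Bigl|\int v\tilde r\,d\nu\Bigr|^2\le\int\tilde r^2d\nu,\qquad
\Bigl|\int Tv\,\tilde r\,d\nu\Bigr|^2\le\|T\Theta T^\top\|\int_{v\ne0}\frac{\tilde r^2}{|v|}\,d\nu.
\]
Use $\E\tilde r^2\le u^{3/2}$ in the first bound and $\E\tilde r^2\le u^2$ in the second.

(b) By \eqref{scoreid} and \eqref{scoredec},
$(e^tI-e^{-t}\Gamma)\rho_t=\E[\xi+b\,|\,W_t]-e^{-t}\Gamma W_t$. The matrix on the left commutes with
$\Sigma_\delta$ and dominates it. Finally,
$\E|b|^2\le\int_{|v|\le\delta}u^3d\nu\lesssim L\delta^3/\sigma^6$ and
$\E|\Gamma W_t|^2\le\tr\Gamma\lesssim L/\delta$.

(c) By de Bruijn's identity, the relative entropy equals $\int_t^\infty\E|\rho_s|^2ds$. Now use (a)
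with $T=I$.
\end{proof}

\subsection{A band-limited majorant}

We write $\hat m(s)=\int m(x)e^{-isx}dx$, in the sense of distributions.

\begin{Lem}\label{beurling}
There is $c_1>0$ such that for each $\eta\in[0,1]$ some smooth function $m\ge\ind_{(-\infty,0]}$ has
the following properties.
\begin{itemize}
\item[(a)] $m(k)=\ind\{k\le0\}$ and $m'(k)=-\ind\{k=0\}$ for integers $k$.
\item[(b)] $|m-\ind_{(-\infty,0]}|+|m'|\lesssim(1+x^2)^{-1}$ and
$\int(m-\ind_{(-\infty,0]})=\frac12-\eta c_1$.
\item[(c)] $\hat m(s)=0$ for $|s|\ge5\pi/2$, and for $|s|\ge2\pi$ if $\eta=0$. On $\{|s|\ge\pi\}$,
$\hat m$ is Lipschitz with an absolute constant, and $\hat m(\pm2\pi)=\eta c_1/2$.
\end{itemize}
\end{Lem}

\begin{proof}
Beurling's function is
\[
\mathcal B(x)=\frac{\sin^2\pi x}{\pi^2}
\Bigl(\frac2x+\sum_{k\ge0}\frac1{(x-k)^2}-\sum_{k\ge1}\frac1{(x+k)^2}\Bigr).
\]
It majorizes $\operatorname{sign}$, and $\int(\mathcal B-\operatorname{sign})=1$. The Fourier transform
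of $\mathcal B'$ is Lipschitz and supported in $[-2\pi,2\pi]$; see \cite[\S2]{Va85}. So
$m_0(x)=(1+\mathcal B(-x))/2$ settles the case $\eta=0$. For $x>0$, convexity gives
\[
\sum_{k\ge1}(x+k)^{-2}\le\frac1{x+1/2},\qquad\sum_{k\ge0}(x+k)^{-2}\ge\frac1x+\frac1{2x^2}.
\]
It follows that $m_0-\ind_{(-\infty,0]}\ge c\sin^2(\pi x)/(1+x^2)$. For small $c_1$ we may therefore
take
\[
m(x)=m_0(x)-\frac{\eta c_1}2\,\sin^2(\pi x)\Bigl(\frac{\sin(\pi x/4)}{\pi x/4}\Bigr)^2.\qedhere
\]
\end{proof}

\end{document}
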